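\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\renewcommand{\S}{{\mathbb S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\dHe}{{\dot H^1_e}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\far}{{\rm far}}
\newcommand{\near}{{\rm near}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{The threshold manifold for near soliton equivariant wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study co-rotational wave maps from $\R^{2+1}$ to $\S^2$ whose data are small localized perturbations of the degree one soliton. The data which scatter to the soliton form an analytic manifold of codimension one. All solutions on one side of it blow up in finite time. All solutions on the other side are global, and their soliton spreads out at an almost self-similar rate. This proves a conjecture of Bejenaru, Krieger and Tataru.
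\end{abstract}

\maketitle

\section{Introduction}

A co-rotational wave map from $\R^{2+1}$ to $\S^2$ is described by its polar angle $u(t,r)$, which solves
\begin{equation}\label{wm}
u_{tt}-u_{rr}-\frac{u_r}{r}+\frac{\sin 2u}{2r^2}=0 .
\end{equation}
The energy
\[
\mathcal E(u)=\pi\int_0^\infty\Big(u_t^2+u_r^2+\frac{\sin^2u}{r^2}\Big)\,rdr
\]
is conserved and scale invariant. Among the maps with $u(t,0)=0$ and $u(t,\infty)=\pi$ its minimum is $4\pi$, attained by the solitons
\[
Q_\lambda(r)=Q(\lambda r),\qquad Q(r)=2\arctan r .
\]
A solution with energy near $4\pi$ remains near $Q_{\lambda(t)}$ for some function $\lambda(t)$. Conservation of energy says very little about this function. Bejenaru, Krieger and Tataru \cite{BKT} single out four behaviors:
\begin{itemize}
\item \emph{Type 1:} $\lambda$ tends to infinity in finite time.
\item \emph{Type 2:} the solution is global and $\lambda(t)\to\infty$.
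\item \emph{Type 3:} the solution is global and $\lambda(t)\to0$.
\item \emph{Type 4:} the solution is global, and $\lambda$ and $\lambda^{-1}$ are bounded.
\end{itemize}

Solutions of Type 1 were found by Krieger, Schlag and Tataru \cite{KST} and by Rapha\"el and Rodnianski \cite{RR}; see \cite{RS} for higher equivariance classes. The paper \cite{RR} produces an open set of data for which
\[
\lambda(t)=(T_+-t)^{-1}e^{\sqrt{|\log(T_+-t)|}+O(1)},
\]
and Kim \cite{Ki} identified the $O(1)$ term. Other blow-up rates are constructed in \cite{JLR,Je}. In \cite{BKT} a codimension two family of Type 4 solutions is built by prescribing at $t=\infty$ a Schwartz radiation with two vanishing moments. Using slowly decaying radiation, Pillai \cite{Pi1,Pi2} obtained solutions of Types 2 and 3, as well as solutions with oscillating $\lambda$. The soliton resolution theorems \cite{CKLS,DKMM,JL2} apply to all of these solutions, but do not tell which behavior a given initial datum leads to.

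For perturbations which are small in a norm with additional regularity and decay, the following picture was proposed in \cite{BKT}.

\begin{conj}
The small data which lead to Type 4 solutions form a set of codimension one, with Type 1 solutions on one side and Type 3 solutions on the other.
\end{conj}

We prove this, and we find the behavior of $\lambda$ in each of the three cases.

\begin{theorem}\label{t:intro}
A neighborhood of $(Q,0)$ in a weighted Sobolev space is divided into two open sets by a real analytic hypersurface. On the hypersurface the solutions scatter to $Q$, and $\lambda(t)=1+O(1/\log t)$. In one of the open sets all solutions blow up in finite time, with
\begin{equation}\label{rate1}
\lambda(t)=(T_+-t)^{-1}e^{(1+o(1))\sqrt{|\log(T_+-t)|}},\qquad t\to T_+ .
\end{equation}
In the other one all solutions are global, with
\begin{equation}\label{rate3}
\lambda(t)=t^{-1}e^{(1+o(1))\sqrt{\log t}},\qquad t\to\infty .
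\end{equation}
\end{theorem}

The detailed statement is Theorem~\ref{t:main}. In particular there are no Type 2 solutions in this neighborhood. The dimension missing from \cite{BKT} consists of Type 4 solutions which relax logarithmically, one of the possibilities raised there. As far as we know, the stable regime \eqref{rate3} has not been exhibited before. The rate \eqref{rate1} is less precise than those in \cite{RR,Ki}, but it holds on an entire side of the threshold. We treat the Cauchy problem for small data, and do not revisit the final state problem for large radiation, which is also covered in \cite{BKT}.

Similar threshold pictures are known for the critical gKdV equation \cite{MMNR} and for the quintic wave equation \cite{KS,KNS}. In the latter case the instability comes from a negative eigenvalue. Here it comes from a zero resonance, along which linear waves grow like $t/\log t$.

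Several tools are borrowed. The spectral theory is that of \cite{KST,BT,BKT}. The gauge derivative is used as in \cite{GKT,BKT}. The idea of controlling blow-up by a second order energy with a favorably signed error is due to \cite{RS,RR}. Weighted energy identities in cones are used as in \cite{ST}, and corrected momenta in the spirit of \cite{JL1,Ro}.

\subsection{Notations}
We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and the inner product of $L^2(rdr)$, and $\|\cdot\|_{r<R}$ etc.\ for restricted norms. Further,
\[
\|f\|_{\dHe}=\|f_r\|+\|f/r\|\ges\|f\|_{L^\infty},\qquad \la r\ra=(1+r^2)^{1/2},\qquad \ell(t)=1+\log t .
\]
The $H^k_e$ norm of $f$ is the $H^k(\R^2)$ norm of $f(r)e^{i\theta}$. We set
\[
\phi=\sin Q=\frac{2r}{1+r^2},\qquad Q^\mu=Q(\cdot/\mu),\qquad \phi^\mu=\phi(\cdot/\mu).
\]
We fix $0\le Z\in C_c^\infty(\frac12,2)$ with $\la Z,\phi\ra=1$, and a smooth nonincreasing $\chi$ which equals $1$ on $[0,\frac32]$ and $0$ on $[2,\infty)$. The initial time is $t=1$, and $[1,T_+)$ is the lifespan.

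\section{The gauge derivative and the scale of the soliton}

Let
\[
p=u_t,\qquad w=u_r-\frac{\sin u}r,\qquad A=\partial_r-\frac{\cos u}r .
\]
Then $\mathcal E(u)=4\pi+\pi\|(p,w)\|^2$, and \eqref{wm} becomes
\begin{equation}\label{dirac}
w_t=Ap,\qquad p_t=w_r+\frac{1+\cos u}{r}\,w .
\end{equation}
Direct computation gives
\begin{align}
\partial_t(p\sin u)&=r^{-1}\partial_r(rw\sin u)+\cos u\,(p^2-w^2),\label{id1}\\
\partial_t((1-\cos u)p)&=\partial_r((1-\cos u)w)+\sin u\,(p^2-w^2).\label{id2}
\end{align}
Suppose more generally that $y_t=x_r-cx/r$ and $x_t=y_r+(1+c)y/r+F$. If $\alpha_t=f_r$ and $\alpha_r=f_t$, then
\begin{equation}\label{mult}
\begin{split}
\partial_t\Big(\alpha\frac{x^2+y^2}2+fxy\Big)={}&\frac1r\partial_r\Big(r\alpha xy+rf\frac{x^2+y^2}2\Big)\\
&-\frac fr\Big(\frac12+c\Big)(x^2-y^2)+F(\alpha x+fy).
\end{split}
\end{equation}

The linearization of \eqref{wm} at $Q$ is $\zeta_{tt}+H\zeta=0$, where
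\[
H=L^*L=H_0-\frac{2\phi^2}{r^2},\qquad L=\partial_r-\frac{\cos Q}{r},\qquad H_0=-\partial_r^2-\frac1r\partial_r+\frac1{r^2}.
\]
We have $L\phi=0$ and $\|\phi\|^2_{r<R}=4\log R+O(1)$. Conjugation by $r$ turns $H_0$ into the radial Laplacian in $\R^4$, so we have the Strichartz estimate
\begin{equation}\label{str}
\|r^{-2/3}f\|_{L^3_tL^6}\les\|f(0)\|_{\dHe}+\|f_t(0)\|+\|(\partial_t^2+H_0)f\|_{L^1_tL^2}.
\end{equation}

\begin{lemma}\label{l:ode}
Let $|c-\cos Q|\le\frac1{10}$ and $f_r-cf/r=k$. Set $m(r)=\min(r,1/r)^{3/4}$. Then
\[
|f(r)|\les m(r)|\la f,Z\ra|+\int_{\min(r,1/2)}^{\max(r,2)}m(r/s)|k(s)|\,ds .
\]
In particular $\|f\|_{L^\infty\cap\dHe(r<R)}\les|\la f,Z\ra|+\|k\|_{r<R}$ for $R\ge2$.
\end{lemma}

\begin{proof}
Integrate the equation from a point of $[\frac12,2]$ where $|f|\les|\la f,Z\ra|$. For $s$ between that point and $r$ we have $\exp\int_s^r c\,d\rho/\rho\les m(r/s)$. The second bound is Young's inequality for the measure $ds/s$.
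\end{proof}

We recall three known facts about solutions with $\|(p,w)\|\les\eps\ll1$.

First, by orbital stability \cite{Co,RS} there is a $C^1$ function $\mu(t)$ such that
\[
u=Q^\mu+\gamma,\qquad \la\gamma,Z(\cdot/\mu)\ra=0,\qquad\|\gamma\|_{\dHe}\les\eps .
\]
From now on $\lambda=1/\mu$. Lemma~\ref{l:ode}, rescaled, applies with $f=\gamma$ and $k=w$. Differentiating the orthogonality condition we obtain $\gamma_t=p+\mu'\phi^\mu/\mu$ and
\begin{equation}\label{mod}
\la\gamma_t,Z(\cdot/\mu)\ra=\mu\mu'\,O(\|\gamma\|_{L^\infty(r<2\mu)})=\la p,Z(\cdot/\mu)\ra+\mu\mu' .
\end{equation}
Hence $|\mu'|\les\|p\|_{r<2\mu}\les\eps$.

Second, the solution can be continued as long as $\mu$ is bounded from below \cite{STZ,St}. On compact subintervals of the lifespan, weighted Sobolev norms stay finite and the solution depends continuously on the data.

Third, by \cite[Part II, Theorem 1.1]{CKLS},
\begin{equation}\label{noss}
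\mu(t)=o(T_+-t)\ \text{ if }T_+<\infty,\qquad \mu(t)=o(t)\ \text{ if }T_+=\infty .
\end{equation}
This last fact is used only to determine the rates.

\subsection{The main result}
We take data
\[
u(1)=Q+\psi_0,\qquad u_t(1)=\psi_1,\qquad \|\psi\|_{\cD}:=\|\la r\ra^3\psi_0\|_{H^3_e}+\|\la r\ra^3\psi_1\|_{H^2_e}<\infty .
\]
Every $\psi\in\cD$ can be written as
\[
\psi=\psi^\perp+s\,(0,Z),\qquad s=\la\psi_1,\phi\ra,\qquad \psi^\perp\in\cD_0:=\{\psi\in\cD:\la\psi_1,\phi\ra=0\}.
\]

\begin{theorem}\label{t:main}
There are $\eps>0$ and a real analytic function $\Phi$ on the ball $\|\psi^\perp\|_{\cD}<\eps$ of $\cD_0$, with $|\Phi(\psi^\perp)|\les\|\psi^\perp\|_{\cD}^2$, such that the following holds for $\psi^\perp$ in this ball and $|s|\le\eps$.

a) If $s=\Phi(\psi^\perp)$ then $u$ is global and
\begin{equation}\label{rate4}
\lambda(t)=1+\frac{\alpha_\infty+o(1)}{4\log t},\qquad \alpha_\infty=\la\psi_0,\phi\ra+O(\|\psi\|_{\cD}^2).
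\end{equation}
Moreover there is a solution of $\zeta^+_{tt}+H\zeta^+=0$ for which $\|u-Q-\zeta^+\|_{\dHe}+\|u_t-\zeta^+_t\|\to0$ as $t\to\infty$.

b) If $s>\Phi(\psi^\perp)$ then $T_+<\infty$ and \eqref{rate1} holds.

c) If $s<\Phi(\psi^\perp)$ then $u$ is global and \eqref{rate3} holds.
\end{theorem}

Sections~\ref{s:ft} and \ref{s:lin} show that linear waves have a single growing mode, whose amplitude is $\beta=\la\zeta_t,\phi\ra$. In Section~\ref{s:trap} we prove that a nonlinear solution either stays trapped near $Q$, which happens exactly on the graph of $\Phi$, or exits through this mode at some large time $T$. Section~\ref{s:exit} describes the solution at time $T$. After that time perturbation theory around $Q$ is no longer available. The two signs of $\beta(T)$ are treated in Sections~\ref{s:blow} and \ref{s:exp} by means of the identities \eqref{id1}--\eqref{mult}.

\section{The Fourier representation of the linear flow}\label{s:ft}

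The following facts are taken from \cite[Section 3.1]{BKT}. There are real solutions $\phi_\xi$ of $H\phi_\xi=\xi^2\phi_\xi$, $\xi>0$, such that $f\mapsto\hat f(\xi)=\la f,\phi_\xi\ra$ is an isometry onto $L^2(d\xi)$, with $f=\int\hat f\phi_\xi\,d\xi$. They satisfy
\begin{align*}
\phi_\xi&=q(\xi)\big(\phi+O(\xi^2r\log(1+r^2))\big), && r\xi\les1,\\
\phi_\xi&=r^{-1/2}\,{\rm Re}\big(e^{ir\xi}O(1)\big), && r\xi\ges1 .
\end{align*}
Here $q\approx\xi^{-1/2}|\log\xi|^{-1}$ for $\xi\ll1$, and $q\approx\xi^{3/2}$ for $\xi\ges1$. The upper bounds for $q$ and for the $O$ terms persist under any number of derivatives $\xi\partial_\xi$. Finally $|L\phi_\xi|\les\xi r^{-1/2}$ for all $r,\xi$.

Let $S(t)=\sin(t\sqrt H)/\sqrt H$. Given a function $\zeta$, we always write
\[
a=\la\zeta,Z\ra,\qquad g=\zeta-a\phi,\qquad G=\|r^{-1}\la r\ra^{-2}g\| .
\]
By Lemma~\ref{l:ode}, $G\les\|g\|_{\dHe}\les\|L\zeta\|$.

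\begin{lemma}\label{l:kernel}
a) If $\zeta_{tt}+H\zeta=0$ then $\|(g_t,L\zeta)(\cdot,r)\|_{L^2_t}\les r^{-1/2}\|(\zeta_t,L\zeta)(0)\|$. If $\zeta=S(t)f$ then $\|g(\cdot,r)\|_{L^2_t}\les r^{1/2}\|f\|$.

b) Let $t\ge2$, let $f$ be supported in $r\le t/4$, and let $\zeta=S(t)f$. Then for $r\le t/4$
\[
a=\kappa(t)\la f,\phi\ra+\la K_1(t),f\ra,\qquad g=K_1(t,r)\la f,\phi\ra+\la K_2(t,r,\cdot),f\ra .
\]
For $r,r'\le t/4$ and $j\le2$ the kernels satisfy
\[
|\partial_t^jK_1|\les\frac{r}{t^{1+j}\ell(t)},\qquad|K_1|\les\frac{r\log(2+r)}{t\,\ell(t)^2},\qquad|\partial_t^jK_2|\les\frac{rr'}{t^{3+j}} .
\]
Also $|\kappa''|\les t^{-1}\ell(t)^{-2}$, and $\kappa'\approx\kappa/t\approx1/\ell(t)$ for large $t$.

c) If $\zeta=S(t)f$ then $\int_0^\infty G\,dt\les\|\la r\ra^{3/4}f\|$.
\end{lemma}

\begin{proof}
The symbol $\hat Z$ equals $q(1+O(\xi^2))$ for small $\xi$ and decays rapidly for large $\xi$. Let $e_\xi=\phi_\xi-\hat Z(\xi)\phi$. The terms $q\phi$ cancel at low frequency, so the expansions above give $e_\xi=\sum_{j=-1}^1e^{ijr\xi}\sigma_j(r,\xi)$ with
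\[
|(\xi\partial_\xi)^k\sigma_j|\les\min\Big\{r^{-1/2},\ r\xi^{3/2},\ r\xi^{3/2}\frac{\log(2+r)}{\log(2+1/\xi)}\Big\}.
\]
In particular $|e_\xi|\les\min(r^{-1/2},\xi r^{1/2})$. Since $g=\int\hat\zeta e_\xi\,d\xi$, part (a) follows from Plancherel's theorem in $t$.

For (b), let $\kappa$, $K_1$, $K_2$ be the integrals of $\xi^{-1}\sin(t\xi)$ against $\hat Z^2$, $\hat Ze_\xi(r)$ and $e_\xi(r)e_\xi(r')$ respectively. All phases are $\xi$ times a number of size $t$. We decompose dyadically in $\xi$ and integrate by parts where $\xi>1/t$. The sums are dominated by $\xi\approx1/t$, which gives the upper bounds. In the same way $\kappa'(t)=\int_0^{1/t}\hat Z^2d\xi+O(\ell(t)^{-2})$, which gives the remaining claim.

For (c), the interval $t\le4$ is covered by the energy estimate. Consider $t\in[\tau,2\tau]$ with $\tau\ge4$. By (a), the region $r>\tau/4$ contributes $O(\tau^{-1})\|f\|$ to $\int G\,dt$. Again by (a), the part of $f$ in $r>\tau/4$ contributes $O(\tau^{-1/4})\|\la r\ra^{3/4}f\|$. By (b), the rest contributes $O(\ell(\tau)^{-2})\|\la r\ra^{3/4}f\|$. These bounds are summable over dyadic $\tau$.
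\end{proof}

\section{Linear estimates for the $H$ wave equation}\label{s:lin}

We consider, on an interval $[1,T]$ with $T\le\infty$, the problem
\begin{equation}\label{lin}
\zeta_{tt}+H\zeta=F,\qquad(\zeta,\zeta_t)(1)=(\zeta_0,\zeta_1).
\end{equation}
All time integrals and suprema are restricted to this interval. For a function $k(t)$ let $[k]=\sup_{\tau\ge1}\tau\int_\tau^{2\tau}|k|\,dt$. The size of the data and of the source is measured by
\[
D=\|\la r\ra^{7/4}\zeta_0\|_{H^2_e}+\|\la r\ra^{7/4}\zeta_1\|+\|F\|_Y,
\]
where
\[
\|F\|_Y=[\|F\|_*],\qquad\|F(t)\|_*=\|\la r\ra^{3/4}(1+r/t)F(t)\|.
\]
The growing mode is measured by
\[
\beta(t)=\la\zeta_t,\phi\ra=\la\zeta_1,\phi\ra+\int_1^t\la F,\phi\ra\,ds,\qquad B=\sup_t\frac{t|\beta(t)|}{\ell(t)} .
\]
Note that $|\la F,\phi\ra|\les\|F\|_*$. For the solution we use
\[
\cC(t)=\|\zeta\|+\|(t+r)(\zeta_t+L\zeta)\|+\|\la t-r\ra(\zeta_t,L\zeta)\|
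\]
and
\begin{align*}
\|\zeta\|_X={}&[G]+[a'']+\sup_t\Big(|a|+t|a'|+t\|\la r\ra^{-3/4}\zeta_t\|_{r<t/16}+\ell(t)^{-1/2}\cC(t)\Big)\\
&+\sup_t\ t^{3/4}\|r^{-2/3}g\|_{L^3([t,t+1];L^6(r<1))}.
\end{align*}
We also need the dyadic quantities
\[
d(\tau)=\tau\int_\tau^{2\tau}\|F\|_*dt,\qquad x(\tau)=\sup_{[\tau,2\tau]}(|a|+t|a'|)+\tau\int_\tau^{2\tau}(G+|a''|)\,dt .
\]

\begin{proposition}\label{p:lin}
a) Uniformly in $T$, the solution of \eqref{lin} satisfies
\begin{equation}\label{linest}
\|\zeta\|_X\les D+B,\qquad|a-\beta\kappa|+t|a'-\beta\kappa'|\les D,\qquad B\les D+\sup|a| .
\end{equation}

b) Let $T=\infty$ and $\beta(\infty)=0$. Let $\omega\le1$ be nonincreasing, with $\omega(1)=1$ and $\ell^{3/4}\omega$ nondecreasing. Then $\sup x/\omega\les D+\sup d/\omega$. If $d\les\ell^{-3/2}$, then
\[
\lim_{t\to\infty}4a(t)\log t=\la\zeta_0,\phi\ra-\int_1^\infty(s-1)\la F,\phi\ra\,ds .
\]
\end{proposition}

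\begin{proof}
\emph{Local bounds.} We subtract $\chi(t)\zeta_0$ from $\zeta$ and regard $\zeta_1$ as the source $\delta_{t=1}\zeta_1$. This reduces matters to zero data; a measure in time is harmless, since we only use Duhamel's formula and Minkowski's inequality. Bounded times are covered by the energy estimate, so let $t\in[\tau,2\tau]$ with $\tau$ large.

Let $F_\far$ be the restriction of $F(s,r)$ to $s<\tau/2$, $r<\tau/8$. Let $F_\near$ be the rest of $F$ up to time $2\tau$, and split $\zeta$ accordingly. Put $m=\la F_\far,\phi\ra$ and $\beta_\far=\int m\,ds$. Since $\int_1^\tau s\|F\|_*ds\les D\ell(\tau)$, we have
\begin{gather*}
\|F_\near\|_{L^1L^2}+|\beta(t)-\beta_\far|\les D/\tau,\\
\int s|m|\,ds\les D\ell(\tau),\qquad\int\la|F_\far|,r\ra\,ds\les D\tau^{1/4}\ell(\tau).
\end{gather*}
By the energy estimate, $\|\partial_t\zeta_\near\|+|a_\near'|\les D/\tau$ and $|a_\near|\les D$. For the far part we use Lemma~\ref{l:kernel}(b). We replace $\kappa(t-s)$ and $K_1(t-s)$ by their values at $s=0$, estimating the difference by the next derivative. For $j=0,1$ this gives
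\[
\partial_t^ja_\far=\beta_\far\,\partial_t^j\kappa(t)+O(D\tau^{-j}),\qquad|\partial_t^jg_\far|\les(D+B)\,r\tau^{-2-j}\quad(r\le\tau/8).
\]
We have now proved the second bound in \eqref{linest}, and the required bounds for $a$, $a'$ and $\la r\ra^{-3/4}\zeta_t$. The third bound in \eqref{linest} follows from the second one and $|\beta|\les D$.

Next we estimate $\int_\tau^{2\tau}G\,dt$. By Lemma~\ref{l:kernel}(a) the region $r>\tau/8$ contributes $O(\tau^{-1})\|F\|_{L^1L^2}$. In $r\le\tau/8$ the far part has just been estimated. The part of $F_\near$ with $s<\tau/2$ has $L^1L^2$ norm $O(D\tau^{-7/4}\ell(\tau))$, so by Lemma~\ref{l:kernel}(a) it contributes $O(D\tau^{-9/8})$. The part with $s\ge\tau/2$ contributes $O(D/\tau)$ by Lemma~\ref{l:kernel}(c). Thus $[G]\les D+B$. The same holds for $[a'']$, because $a''=\la F,Z\ra-\la g,HZ\ra$.

\emph{The conformal energy.} We return to the original $\zeta$ and normalize $D+B=1$. In this step $x=\zeta_t$, $y=L\zeta$ and $P=1+\cos Q=2\la r\ra^{-2}$. The energy estimate and Lemma~\ref{l:ode} give $\|(x,y)\|+\|\zeta/\la r\ra\|\les1$. Define
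\[
E=\int\Big((t^2+r^2)\frac{x^2+y^2}2+2tr\,xy+(1+2\cos Q)\Big(tx\zeta-\frac{\zeta^2}2\Big)\Big)rdr
\]
and
\[
A_1=tx+ry-\zeta,\qquad A_2=ty+rx,\qquad N=\|(A_1,A_2)\| .
\]
Since $\la ry,\zeta\ra=-\la P\zeta,\zeta\ra$, we have
\[
2E=N^2+4\la P\zeta,A_1-ry\ra=N^2+O(N+1).
\]
Using \eqref{mult} and integrating by parts we obtain
\[
E'=-4t\int\phi^2\cos Q\,\zeta^2\,\frac{dr}r+\la F,\,tA_1+rA_2+2tP\zeta\ra .
\]
As $\int\phi^4\cos Q\,dr/r=0$, the first term contains no multiple of $a^2$, and so it is $O(tG)$. The second term is $O(t\|F\|_*(N+1))$. It follows that $N\les\ell(t)$.

To pass from $N$ to $\cC$, pair the relation $(t^2-r^2)y+r\zeta=tA_2-rA_1$ with $r\zeta/(t+r)^2$. After an integration by parts this gives
\[
\int\frac{r\zeta^2}{t+r}\,rdr=\Big\la tA_2-rA_1,\frac{r\zeta}{(t+r)^2}\Big\ra+\int\frac{t-r}{t+r}P\zeta^2\,rdr .
\]
Hence the left side is $O(N^2+1)$. The same relation then gives $\|(t-r)y\|\les N+1$, and Lemma~\ref{l:ode} gives $\|g\|_{r<t/2}\les N+1$. So $\|\zeta\|\les N+\ell(t)^{1/2}$. Finally $(t\pm r)(x\pm y)=A_1\pm A_2+\zeta$. Therefore
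\[
\cC\les N+\ell(t)^{1/2}\les\ell(t).
\]

Now we improve the estimate for the source term. In $r<t/16$ we use the local bound for $t\zeta_t$, together with $\|y\|_{r<t/2}+\|g/r\|_{r<t/2}\les\cC/t$. Elsewhere we use the decay of the weight. This yields
\[
\|\la r\ra^{-3/4}(1+r/t)^{-1}(A_1+rA_2/t+2P\zeta)\|\les1+t^{-3/4}\cC\les1 .
\]
Thus $|E'|\les t(G+\|F\|_*)$. We conclude that $N^2\les\ell(t)$ and $\cC\les\ell(t)^{1/2}$.

\emph{The Strichartz norm.} We have $g_{tt}+H_0g=F-a''\phi+2\phi^2r^{-2}g$. By \eqref{str} and finite speed of propagation, the norm on $[t,t+1]\times\{r<1\}$ is $O((\cC(t)+1)/t)$. This completes (a).

\emph{Part (b).} Let $D_\omega=D+\sup d/\omega$. Then $|\beta(t)|\les D_\omega\,\omega(t)/t$ and $\int_1^\tau s\|F\|_*ds\les D_\omega\,\ell(\tau)\omega(\tau)$. So every term in the proof of the local bounds gains a factor $\omega(\tau)$. The one exception is the part $r>\tau/8$ of $G$, which we now bound by $\tau^{-3}\cC$.

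If $d\les\ell^{-3/2}$, then $a_\near$ and $\beta_\far\kappa$ are $O(\ell^{-3/2})$, and $\int s\|F\|_*ds$ converges. Since $\kappa(t)-\kappa(t-s)=s\kappa'(t)+O(s\ell(t)^{-2})$, we get $a(t)/\kappa'(t)\to-\int s\la F,\phi\ra\,ds$. Here $F$ includes the sources coming from the data, and evaluating their contribution gives the stated expression.

It remains to find the constant in $\kappa'$. Apply (a) to $\zeta=S(t-1)Z$, which is supported in $r\le t+1$ and has $\beta=1$. We get
\[
t-1=\la\zeta,\phi\ra=4a\log t+O(\cC)=4\kappa(t)\log t+O(t\,\ell(t)^{-1/2}).
\]
Since $\kappa'=\kappa/t+O(\ell^{-2})$, it follows that $4\kappa'(t)\log t\to1$.
\end{proof}

\section{The trapped solutions}\label{s:trap}

\subsection{The nonlinearity}
As long as $u$ is close to $Q$ we write
\[
u=Q^{1-a}+g,\qquad\la g,Z\ra=0,\qquad\zeta=a\phi+g .
\]
Thus $u=Q+\zeta+\Theta(a)$, where $\Theta(a)=Q^{1-a}-Q-a\phi$. The function $\Theta$ vanishes to second order at $a=0$, and all its $a$-derivatives are $O(r\la r\ra^{-4})$. Then $\zeta$ solves \eqref{lin} with
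\[
F(\zeta)=-\partial_t^2\Theta(a)-n(a,g),\qquad n=\frac{\sin(2Q^{1-a}+2g)-\sin2Q^{1-a}-2g\cos2Q}{2r^2}.
\]
The data $(\zeta_0,\zeta_1)$ depend analytically on $\psi$, and they equal $\psi+O(\|\psi\|_\cD^2)$ in the norm used in $D$.

\begin{lemma}\label{l:nl}
Let $\zeta$ be complex valued and small in $X$. If $\dot\zeta=c\phi+\tilde\zeta$ with $c$ constant, then
\[
\|dF(\zeta)\dot\zeta\|_Y\les\|\zeta\|_X(|c|+\|\tilde\zeta\|_X).
\]
In particular $F$ is analytic from a ball in $X$ to $Y$, with $\|F\|_Y\les\|\zeta\|_X^2$. Moreover
\begin{equation}\label{dyad}
d(\tau)\les x(\tau)^2+\tau^{-1/8}\|\zeta\|_X^2 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{l:ode} and the one dimensional Sobolev inequality,
\begin{equation}\label{ptw}
|g|\les\cC/t\quad(r\le t/2),\qquad|g|+|a|\phi\les\cC\,t^{1/2}/r\quad(r\ge t/2).
\end{equation}
Dots will denote the quantities associated with $\dot\zeta$, and we normalize $|c|+\|\tilde\zeta\|_X=1$. The variation of $\partial_t^2\Theta$ is bounded in $\|\cdot\|_*$ by
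\[
|a||\dot a''|+|a''||\dot a|+|a'||\dot a'|+|a'|^2|\dot a|,
\]
which is acceptable. The variation of $n$ is bounded pointwise by
\[
r^{-2}(|a|\phi^2+\phi|g|+|g|^2)|\dot g|+r^{-2}\phi(\phi|g|+|g|^2)|\dot a| .
\]
In $r\ge t/2$, \eqref{ptw} shows that its $\|\cdot\|_*$ norm is $O(t^{-9/4}\ell(t)^{3/2}\|\zeta\|_X)$. In $r\le t/2$ the norm is bounded by
\[
(|a|+t^{-1/8}\|\zeta\|_X)\dot G+|\dot a|G+\|r^{-2}g^2\dot g\|_{r<1}.
\]
By H\"older's inequality and the Strichartz norm, the last term has integral $O(\tau^{-5/4}\|\zeta\|_X^2)$ over $[\tau,2\tau]$. This proves the first bound. Taking $\dot\zeta=\zeta$ and integrating along the segment from $0$ to $\zeta$ gives \eqref{dyad}.
\end{proof}

\subsection{Trapping and exit}
We fix a small absolute constant $\eta$, and then take $\eps$ small in terms of $\eta$. Let $X(t)$ and $B(t)$ be the quantities $\|\zeta\|_X$ and $B$ for the interval $[1,t]$. Proposition~\ref{p:lin} and Lemma~\ref{l:nl} give $X\les\eps+X^2+B$. By continuity,
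\begin{equation}\label{XB}
X(t)\les\eps+B(t)\qquad\text{as long as }B(t)\le\eta .
\end{equation}
We say that $u$ is \emph{trapped} if $B(t)<\eta$ throughout its lifespan. Otherwise its \emph{exit time} $T$ is the first time when $B=\eta$, so that $|\beta(T)|=\eta\ell(T)/T$. Since $B(t)\les t(\eps+B(t)^2)$, we have $T\ges\eps^{-1/2}$.

\begin{proposition}\label{p:trap}
There is a function $\Phi$ as in Theorem~\ref{t:main} with the following properties. If $s=\Phi(\psi^\perp)$ then $u$ is trapped and satisfies part (a) of the theorem. Otherwise $u$ exits, and $\beta(T)$ has the sign of $s-\Phi(\psi^\perp)$.
\end{proposition}

\begin{proof}
A trapped solution is global by \eqref{XB}, and $\beta(\infty)=0$. Hence $\beta(t)=-\int_t^\infty\la F,\phi\ra\,ds$. It follows that $B\les X^2$ and $\|\zeta\|_X\les\|\psi\|_\cD$.

\emph{Uniqueness.} Given $(\zeta_0,\zeta_1,F)$ on $[1,\infty)$, let $\Gamma=\la\zeta_1,\phi\ra+\int_1^\infty\la F,\phi\ra\,ds$. Let $\mathcal T(\zeta_0,\zeta_1,F)$ be the solution of \eqref{lin} with $\zeta_1$ replaced by $\zeta_1-\Gamma Z$. This solution has $\beta(\infty)=0$, so $\mathcal T$ is a bounded linear map into $X$. By Lemma~\ref{l:nl} the equation $\zeta=\mathcal T(\zeta_0,\zeta_1,F(\zeta))$ has a unique small solution, which depends analytically on $\psi$. The corresponding $\Gamma$ is an analytic function of $\psi$, equal to $s+O(\|\psi\|_\cD^2)$. Its zero set is therefore an analytic graph $s=\Phi(\psi^\perp)$, with $|\Phi|\les\|\psi^\perp\|_\cD^2$. A trapped solution is such a fixed point, with $\Gamma=0$, so its data lie on this graph.

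\emph{Existence.} Fix $\psi^\perp$, and let $I_\pm$ be the set of $s\in[-\eps,\eps]$ for which $u$ exits with $\pm\beta(T)>0$. We claim that $s\in I_\pm$ if and only if there is a time $t_0$ with
\[
B(t_0)<\eta,\qquad\pm\beta(t_0)>\frac{\eta\,\ell(t_0)}{2t_0}.
\]
This condition is clearly necessary. It is sufficient because after $t_0$, and as long as $B\le\eta$, the function $\beta$ changes by $O(\eta^2/t_0)$. Thus the disjoint sets $I_\pm$ are relatively open.

If $s=\pm\eps$ then $\beta(1)=\pm\eps+O(\eps^2)$. As long as $|\beta|\le2\eps$ and $B\le\eta$, \eqref{XB} gives $X(t)\les\min(\eps t,\eta)$. So $\beta$ changes by at most
\[
C\sum_{\tau\text{ dyadic}}\tau^{-1}\min(\eps\tau,\eta)^2\les\eps\eta .
\]
Hence $\pm\eps\in I_\pm$. By connectedness some $s$ gives a trapped solution. This $s$ must be $\Phi(\psi^\perp)$, and then $I_+=(\Phi,\eps]$ and $I_-=[-\eps,\Phi)$.

\emph{Asymptotics.} Let $u$ be trapped, $\omega=\max(\ell^{-3/4},1/k)$ and $x_k=\sup x/\omega<\infty$. By \eqref{dyad} and Proposition~\ref{p:lin}(b) we have $x_k\les\|\psi\|_\cD(1+x_k)$. Letting $k\to\infty$ we obtain $x\les\|\psi\|_\cD\,\ell^{-3/4}$, and then $d\les\|\psi\|_\cD^2\,\ell^{-3/2}$. Since $\mu=1-a+O(\cC/t)$ by \eqref{ptw}, the second part of Proposition~\ref{p:lin}(b) gives \eqref{rate4}.

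Finally set $\zeta^+=\zeta+\int_t^\infty S(t-s)F(s)\,ds$. The difference $\zeta-\zeta^+$ is bounded in $\dHe\times L^2$ by $\int_t^\infty s\|F\|\,ds$, which tends to zero. So does $(\Theta(a),\partial_t\Theta(a))$.
\end{proof}

\section{The solution at the exit time}\label{s:exit}

From now on $u$ exits at time $T$. We write
\[
\ell=\ell(T),\qquad\beta=\beta(T)=\pm\frac{\eta\ell}T,\qquad\sigma=\eta\sqrt\ell\ge1,\qquad\tau=t-\frac T2,
\]
and $v=\pi-u$, $z=tu_t+ru_r$.

\begin{lemma}\label{l:exit}
At time $T$ we have $\mu=1+O(\eta)$, $-\mu'\approx\beta/\ell$, and
\begin{gather}
\|u-Q\|+\|(T+r)(p+w)\|+\|\la T-r\ra(p,w)\|\les\sigma,\label{ex1}\\
\|z-\phi\|+\|(T+r)(z_t+Az)\|+\|\la T-r\ra(z_t,Az)\|\les\sqrt\ell,\label{ex2}\\
\int_0^{T/2}p\,\phi^\mu\,rdr=\mu\beta+O(\sigma/T).\label{ex3}
\end{gather}
\end{lemma}

\begin{proof}
We have $X(T)\les\eta$, $\cC(T)\les\sigma$ and $D\les\eta^2$. Also
\[
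p=\zeta_t+O(\eta^2T^{-1}\la r\ra^{-3}),\qquad w=L\zeta+O\big(r^{-1}(|a|\phi^2+\phi|g|+g^2)|g|\big).
\]
So \eqref{ex1} follows from \eqref{ptw} and Lemma~\ref{l:ode}. The local bound for $\zeta_t$ gives $\|p\|_{r<3}\les\eta/T$. By \eqref{mod} and \eqref{linest} we then have $-\mu'=a'+O(\eta^2/T)=\beta\kappa'(T)+O(\eta^2/T)$, which is comparable to $\beta/\ell$.

For \eqref{ex3}, note that $\phi^\mu=\mu\phi+O(\eta\la r\ra^{-3})$. It thus suffices to show that $\int_{T/2}^\infty\zeta_t\phi\,rdr=O(\sigma/T)$. Write $\zeta_t=(\zeta_t+L\zeta)-L\zeta$. We apply the Cauchy--Schwarz inequality to the first term. In the second we integrate by parts, using $L^*\phi=O(r^{-2})$ and $|\zeta(T,T/2)|\les\sigma/T$.

By scale invariance, $z$ solves the linearization of \eqref{wm} at $u$. Write
\[
z=\dot a\,(\phi+\Theta'(a))+\dot g,\qquad\la\dot g,Z\ra=0 .
\]
Then $\dot\zeta=\dot a\phi+\dot g$ solves $\dot\zeta_{tt}+H\dot\zeta=dF(\zeta)\dot\zeta$. The data of $\dot\zeta-\phi$ have size $O(\eps)$. Moreover $|\dot a|\les|\la z,Z\ra|\les1+t|a'|\les1$ on $[1,T]$. By \eqref{linest} and Lemma~\ref{l:nl},
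\[
\|\dot\zeta-\phi\|_X\les1+\eta\|\dot\zeta-\phi\|_X .
\]
So this norm is $O(1)$, and $|z|\les1$. The operator $\partial_r-\cos Q^{1-a}/r$ annihilates $\phi+\Theta'(a)$. Hence
\[
z_t=\dot\zeta_t+O(T^{-1}\la r\ra^{-3}),\qquad Az=L\dot\zeta+O\big(r^{-1}\phi^2|\dot g|+r^{-1}(\phi+|g|)|g|\big),
\]
and \eqref{ex2} follows in the same way as \eqref{ex1}.
\end{proof}

These bounds persist outside the cone $r=\tau$. Let $\partial_\pm=\partial_t\pm\partial_r$. For a function $f$, let $\Psi=r^{1/2}f$ and
\[
\cG_f(t)^2=\int_\tau^\infty\Big((t+r)^2(\partial_+\Psi)^2+(t-r)^2(\partial_-\Psi)^2+\frac{3(t^2+r^2)}{2r^2}\Psi^2\Big)dr .
\]

\begin{lemma}\label{l:ext}
For $T\le t<T_+$ we have $\cG_{v-2/r}\les\sigma$ and $\cG_{z-2/r}\les\sqrt\ell$. On the cone $r=\tau$,
\begin{equation}\label{cone}
|v|+\int_t^{T_+}|p+w|\,dt'\les\frac{\sigma}{\sqrt{T\tau}},\qquad\int_T^{T_+}\big|\tau^2(p+w)^2+\tfrac12\tau(p+w)\sin u\big|\,dt\les\frac{\sigma^2}T .
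\end{equation}
\end{lemma}

\begin{proof}
At time $T$ the bounds for $\cG$ follow from Lemma~\ref{l:exit}. Suppose that $f_{tt}+H_0f=F$, that is, $\partial_+\partial_-\Psi+\frac34r^{-2}\Psi=r^{1/2}F$. The multiplier $(t+r)^2\partial_+\Psi+(t-r)^2\partial_-\Psi$ gives
\[
\partial_t\,\cG_f^2+2(t+r)^2(\partial_+\Psi)^2\big|_{r=\tau}\les\cG_f\,\|(t+r)F\|_{r>\tau}.
\]
Note that $H_0(1/r)=0$. For $f=v-2/r$ we have $F=O(|v|^3/r^2)$, and $rv^2\les1+\|f\|\|f_r\|\les1+\cG_f$ in $r\ge\tau$. So $\cG_f'\les t^{-2}(1+\cG_f)^2$, and $\cG_f\les\sigma$ because $\sigma\ll T$. For $f=z-2/r$ we have $F=2z\sin^2u/r^2$, so $\cG_f'\les\sigma t^{-2}(1+\cG_f)$, which again suffices.

Now take $f=v-2/r$. The flux term gives $\int\tau^2(\partial_+\Psi)^2dt\les\sigma^2$ on the cone. The Sobolev inequality on $\tau\le r\le\tau+T/4$ gives $\Psi^2\les\sigma^2/T$ on the cone, which is the bound for $v$. Also, on the cone,
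\[
-\tau(p+w)=J+\tfrac12\sin v,\qquad J:=\tau\partial_+v+\tfrac12\sin v=\tau^{1/2}\partial_+\Psi+O(1/\tau).
\]
The last integrand in \eqref{cone} is $|J^2+\frac12J\sin v|$. Both integral bounds now follow from the Cauchy--Schwarz inequality.
\end{proof}

\section{Blow-up}\label{s:blow}

\begin{proposition}\label{p:blow}
If $\beta>0$ then $T_+<\infty$ and \eqref{rate1} holds.
\end{proposition}

In this section implicit constants may depend on $\eta$. We work in $\Omega_t=\{r\le t-T/4\}$, with
\[
b=-\mu',\qquad\Lambda=\log\frac1b,\qquad n=\log\frac{\mu(T)}{\mu},\qquad e=\|(p_t,w_t)\|_{\Omega_t},\qquad e_0=\frac{\sqrt\ell}{T^2}.
\]
Recall that $|b|\les\eps$ and $b(T)\approx1/T$. From \eqref{dirac},
\[
tp_t+rw_t=z_t-(1+\cos u)p,\qquad tw_t+rp_t=Az+w\cos u .
\]
Hence $|t-r|\,|(p_t,w_t)|\les|(z_t,Az,p,w)|$. Lemmas~\ref{l:exit} and \ref{l:ext} now give
\begin{equation}\label{strip}
e(T)\les e_0,\qquad\|(p_t,w_t)\|_{T/4\le t-r\le T/2}\les e_0\quad(T\le t<T_+).
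\end{equation}

\subsection{The bootstrap}
Fix $K=K(\eta)$ such that $2\mu(T)/b(T)<(K-1)T$. On an interval $[T,T_1]$ with $T_1<\min(T_+,KT)$ we assume that $b>0$ and
\begin{gather}
|\log b(t)-\log b(t')|\le\tfrac1{10}(1+|n(t)-n(t')|),\label{B1}\\
e\le\bar e:=C_1(e_0+b^2/\mu).\label{B2}
\end{gather}
Here $C_1$ is large, and is chosen before $\eps$. We will improve both assumptions. Once this is done, \eqref{B1} gives
\[
t-T=\int\frac\mu b\,dn\le\frac{2\mu(T)}{b(T)}<(K-1)T,
\]
so that $T_+<KT$.

By \eqref{B1}, for $t'\le t$ we have
\begin{equation}\label{geo}
\frac{b^2}\mu(t')\les\exp\big(-\tfrac45(n(t)-n(t'))\big)\frac{b^2}\mu(t).
\end{equation}
Also $e_0\approx\sqrt\ell\,b(T)^2$ and $\ell\les\Lambda+n$. Therefore
\begin{equation}\label{ebar}
(1+n)e_0\les\sqrt\Lambda\,b^2/\mu,\qquad\bar e\les C_1\sqrt\Lambda\,b^2/\mu .
\end{equation}

We next derive pointwise bounds in $\Omega_t$, rescaling so that $\mu=1$ at the given time. Integrate the second equation in \eqref{dirac} from $r=0$. Its coefficient $1+\cos u$ is nonnegative, and at least $\frac12$ for $r\le1$. Together with Lemma~\ref{l:ode} this gives
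\begin{equation}\label{pt1}
|w|\les\bar e\log^{1/2}(2+r),\qquad|\gamma|\les\bar e\max(r^{3/4},r)\log^{1/2}(2+r).
\end{equation}
We use \eqref{pt1} for $r\le b^{-2}$, and $|\gamma|+\|w\|\les1$ for $r\ge b^{-2}$. As $b^2\le\bar e$, we get
\begin{equation}\label{pt2}
\|\gamma\phi/r\|+\|w\sin u/r\|\les\bar e\Lambda,\qquad\|\gamma\phi w/r\|\les\bar e^2\Lambda^2 .
\end{equation}
Finally $p=b\phi+\gamma_t$ and $A\gamma_t=w_t+O(b|\gamma|\phi/r)$. By Lemma~\ref{l:ode} and \eqref{mod},
\begin{equation}\label{pt3}
\|\gamma_t\|_{L^\infty}+\|\gamma_t/r\|\les\bar e .
\end{equation}

\subsection{The second order energy}
Differentiating \eqref{dirac} in time, we find that
\[
\rho=\frac{p_t^2+w_t^2}2-\frac{\sin u}rp^2w
\]
satisfies
\[
\rho_t=\frac1r\partial_r(rp_tw_t)-\frac{\cos u}rp^3w-3\frac{\sin u}r\,p\,w\,p_t .
\]
Let $h=h(t-r)$ be nondecreasing, equal to $0$ for $t-r\le T/4$ and to $1$ for $t-r\ge T/2$, with $h'\les1/T$. Then
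\begin{equation}\label{E2}
\frac d{dt}\int h\rho\,rdr=\int h'(\rho+p_tw_t)\,rdr-\int h\cos u\,p^3w\,dr-3\int h\sin u\,p\,w\,p_t\,dr .
\end{equation}
Again normalize $\mu=1$. From \eqref{pt1}, \eqref{pt3} and $\|w\|\les\eps$,
\[
\int_{\Omega_t}|\sin u|\,p^2|w|\,dr\les b^2\bar e+\eps\bar e^2,\qquad\int_{\Omega_t}|p|^3|w|\,dr\les b^3\bar e+\bar e^3 .
\]
In the last term of \eqref{E2} we replace $\sin u$ by $\phi$, $p$ by $b\phi$, and $p_t$ by $w_r+(1+\cos Q)w/r$. By \eqref{pt1}--\eqref{pt3} the error is $O(\bar e^3\Lambda^2)$. By \eqref{ebar}, $\bar e^2\Lambda^2\le b^3$ for small $\eps$. The term which remains has a sign:
\[
-3b\int h\phi^2w\Big(w_r+\frac{1+\cos Q}rw\Big)dr=-3b\int\Big(\frac hr+\frac{h'}2\Big)\phi^2w^2dr\le0 .
\]
Undoing the scaling and using \eqref{strip}, we obtain
\[
\frac d{dt}\int h\rho\,rdr\les\frac1T\Big(e_0^2+\frac{b^2}\mu\bar e+\eps\bar e^2\Big)+\frac{b^3}{\mu^2}\bar e .
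\]
We integrate this using $t\le KT$, $b\,dt/\mu=dn$ and \eqref{geo}. The result is
\[
e^2\le C\Big(e_0^2+\frac{b^2}\mu\bar e+\eps\bar e^2\Big),
\]
with $C$ independent of $C_1$. This improves \eqref{B2} when $C_1$ is large. From now on $C_1$ is fixed.

\subsection{The momentum}
Define $t_j$ by $n(t_j)=j$, and let $R_j=c\,\mu(t_j)/b(t_j)$. By \eqref{B1} we may choose $c=c(\eta)$ so that all $R_j\le T/4$. Then $R_0\approx T$ and $R_{j+1}\approx R_j\approx t_{j+1}-t_j$. The last interval $[t_j,t_{j+1}]$ is cut off at $T_1$.

We first bound $w$ in the region $r\approx R_j$, $t\in[t_j,t_{j+1}]$. There $1+\cos u\les b^2\Lambda^2$ by \eqref{pt1}, so by \eqref{dirac} the oscillation of $w$ in $r$ is $O(\bar e)$. Its average in $r$ has time derivative $O(\bar e/R_j)$. For $j=0$ and $t=T$ this average is $O(e_0)$, by \eqref{ex1}. Summing in $j$ with the help of \eqref{geo} we get
\begin{equation}\label{wR}
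|w|\les e_0+\sum_{i\le j}\bar e(t_i)\les(1+j)e_0+b^2/\mu\les\sqrt\Lambda\,b^2/\mu .
\end{equation}

For $t\in[t_j,t_{j+1}]$ let
\[
\Pi_j=\int(1-\cos u)\,p\,\chi(r/R_j)\,dr .
\]
We substitute $p=b\phi^\mu/\mu+\gamma_t$ here and in \eqref{id2}, and use \eqref{pt1}, \eqref{pt3} and $\int\phi^3dr=2$. This gives
\begin{align}
\Pi_j&=4b\Big(\log\frac{R_j}\mu+c_\chi+o(1)\Big)+\int(1-\cos u)\gamma_t\,\chi(r/R_j)\,dr,\label{Pi}\\
\Pi_j'&=(2+o(1))\frac{b^2}\mu+O\Big(\sup_{R_j\le r\le2R_j}|w|\Big),\label{Pi'}
\end{align}
where $c_\chi$ is a constant and $o(1)$ tends to zero with $b$. The integral in \eqref{Pi} is $O(R_j\bar e)=O(b\sqrt\Lambda)$. By \eqref{wR}, $\Pi_j$ changes by $O(b\sqrt\Lambda)$ over the interval. Since $\log(R_j/\mu)=\Lambda+O(1)$, we obtain
\begin{equation}\label{step}
b(t)=b(t_j)\big(1+O(\Lambda^{-1/2})\big),\qquad t_j\le t\le t_{j+1}.
\end{equation}
This improves \eqref{B1}. We have proved that $T_+<\infty$.

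\subsection{The rate}
By \eqref{B1} we have $T_+-t\approx\mu/b$, so $b\to0$ by \eqref{noss}. Since $b^2/\mu$ grows exponentially in $n$, for large $j$ we have $\bar e\approx b^2/\mu$ and $je_0=o(b^2/\mu)$. Consider
\[
(P_j,W_j)(s,y)=\frac{R_j\,\mu(t_j)}{b(t_j)^2}\,(p_t,w_t)(t_j+R_js,R_jy).
\]
By \eqref{step}, $\mu(t_j+R_js)/\mu(t_j)\to1-cs$ for $s<1/c$. Hence any weak limit $(P,W)$ satisfies $\|(P,W)(s)\|\les(1-cs)^{-1}$. By \eqref{dirac}, \eqref{pt1} and \eqref{pt3} it solves
\[
P_s=W_y,\qquad W_s=P_y+P/y\qquad(y>0).
\]
The same equations show that the weak convergence is locally uniform in $s$. The limit system is the acoustic system in $\R^2\setminus\{0\}$ for a radial vector field and a scalar. A point has zero capacity in $\R^2$, so a logarithmic cutoff shows that it holds across the origin. Thus $\|(P,W)(s)\|$ is constant, and letting $s\to-\infty$ we see that $(P,W)=0$.

This has two consequences. First, the oscillation of $w$ at each step of the proof of \eqref{wR} is $o(b^2/\mu)$. So the last term in \eqref{Pi'} is $o(b^2/\mu)$. Second, any limit $k$ of the rescaled functions $\mu b^{-2}\gamma_t$ is bounded and solves $k_y+k/y=0$, so it vanishes. Hence the integral in \eqref{Pi} is $o(b)$.

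Comparing \eqref{Pi} at $t_j$ and $t_{j+1}$ we now find
\[
4\Lambda\,\big(b(t_{j+1})-b(t_j)\big)+4b=(2+o(1))\,b .
\]
Therefore $\Lambda(t_{j+1})^2-\Lambda(t_j)^2\to1$, and $\Lambda^2=(1+o(1))n$. Since $\lambda\approx e^\Lambda/(T_+-t)$ and $n=(1+o(1))|\log(T_+-t)|$, this is \eqref{rate1}. \qed

\section{Expansion}\label{s:exp}

\begin{proposition}\label{p:exp}
If $\beta<0$ then $T_+=\infty$ and \eqref{rate3} holds.
\end{proposition}

Implicit constants are again independent of $\eta$. In this section
\[
\theta=\frac\mu\tau,\qquad\Lambda=\log\frac1\theta,\qquad\delta=\theta\sqrt\Lambda,\qquad P=1+\cos u .
\]
Since $|\mu'|\les\eps$, we have $\theta\les\eps+1/T\les\eps^{1/2}$ for all $t\ge T$.

\subsection{The scaling functional}
Let
\[
M(t)=\int_0^\tau\Big(\tau\,\frac{p^2+w^2}2+rpw+\frac{p\sin u}2\Big)rdr .
\]
By \eqref{mult} and \eqref{id1},
\begin{equation}\label{M'}
M'=-\frac12\int_0^\tau P\,(p^2-w^2)\,rdr+\Big(\tau^2(p+w)^2+\frac\tau2(p+w)\sin u\Big)\Big|_{r=\tau}.
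\end{equation}
By \eqref{ex1} and Lemma~\ref{l:ode}, $\|\gamma(T)\|_{r<T/2}\les\sigma$. Hence \eqref{ex1} and \eqref{ex3} give
\begin{equation}\label{MT}
M(T)=\frac{\mu\beta}2+O\Big(\frac{\sigma^2}T\Big)\le-\frac{\eta\ell}{3T}.
\end{equation}

\begin{lemma}\label{l:coer}
At any time when $M\le0$ we have
\begin{gather}
\tau|M|+\|v\|^2_{r<\tau}\les\mu^2\Lambda,\qquad|v|+|\gamma|\les\theta\Lambda\quad(\tau/2\le r\le\tau),\label{co1}\\
\|(p,w)\|_{r<3\tau/4}+\|p+w\|_{r<\tau}+\|\gamma\|_{L^\infty\cap\dHe(r<3\tau/4)}+|\mu'|\les\delta .\label{co2}
\end{gather}
\end{lemma}

\begin{proof}
All norms in this proof are taken over $r<\tau$. Let $I=\|(\tau^2-r^2)^{1/2}w\|^2$. We complete the square in $p$ and use $-rw\sin u=rP_r+\sin^2u$. This gives
\begin{equation}\label{square}
2\tau M=\|\tau p+rw+\tfrac12\sin u\|^2+I+\tau^2P(\tau)-\|P\|^2-\tfrac14\|\sin u\|^2 .
\end{equation}
For $r\ge4\mu$ we have $|\tan\frac v2|\le0.3$. Also $\partial_r(r\tan\frac v2)=-\frac12rw/\cos^2\frac v2$. Therefore
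\begin{equation}\label{hardy}
r|v(r)|\le3\mu+1.1\int_0^rs|w|\,ds\le3\mu+1.1\Big(\frac I2\log\frac{\tau^2}{\tau^2-r^2}\Big)^{1/2}.
\end{equation}
Since $\int_0^1\log\frac1{1-r^2}\,\frac{dr}r=\frac{\pi^2}{12}$, for $R\ge4\mu$ we obtain
\[
\|v\|^2_{r>R}\le18\mu^2\log(\tau/R)+I .
\]
In this region $P^2+\frac14\sin^2u\le\frac12v^2$. Hence
\begin{equation}\label{hardy2}
\|P\|^2_{r>R}+\tfrac14\|\sin u\|^2_{r>R}\le9\mu^2\log(\tau/R)+\tfrac12I .
\end{equation}
Taking $R=4\mu$, we see from \eqref{square} that $M\le0$ implies
\[
\tau|M|+I+\|\tau p+rw\|^2+\|v\|^2\les\mu^2\Lambda .
\]
With Lemma~\ref{l:ode} and \eqref{mod} this gives \eqref{co2}. For the pointwise bound in \eqref{co1}, split the integral in \eqref{hardy} at $s=\tau(1-\theta^2)$, and use $\|w\|\les1$ on the outer part.
\end{proof}

\subsection{Local energy decay}
The term $Pw^2$ in \eqref{M'} has the unfavorable sign. The next lemma shows that on average it is smaller than $\theta^2$ by a power of $\theta$. Let
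\[
\cW(t)=\int_0^{\tau/2}\frac{w^2+\gamma_t^2}{\la r/\mu\ra^2}\,rdr .
\]

\begin{lemma}\label{l:led}
If $M\le0$ on $[t',t'']\subset[T,T_+)$, then
\[
\int_{t'}^{t''}\cW\,dt\les\int_{t'}^{t''}\theta^{9/4}\Lambda\,dt+\sup_{[t',t'']}\mu\theta^2\Lambda .
\]
\end{lemma}

\begin{proof}
Fix $t_1\in[t',t'']$, and rescale so that $\mu(t_1)=1$. Evaluate $\tau,\theta,\delta$ at $t_1$, and let $R=\theta^{-1/4}$ and $J=[t_1,t_1+R]$. We will show that $\mu$ and $\theta$ change by bounded factors on $J$, and that $\int_J\cW\,dt\les\delta^2$. The lemma then follows by covering $[t',t'']$ with consecutive intervals of this kind. The supremum accounts for the last one.

At time $t_1$ we cut off $(\gamma,p)$ between $r=5\tau/8$ and $r=3\tau/4$. By finite speed of propagation this does not change $\mu$ or $\cW$ on $J$. By \eqref{co2} the new solution has $\|(p,w)\|\les\delta$. So on $J$ we have $|\mu'|\les\delta$, and $\psi=u-Q$ satisfies $\|\psi\|_{\dHe}+\|\psi_t\|\les R\delta\ll1$. Moreover
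\[
|\psi_{tt}+H\psi|\les r^{-2}(\phi\psi^2+|\psi|^3).
\]
By \eqref{str} on unit time intervals, the right side is $O(R^3\delta^2)$ in $L^1(J;L^2)$. Let $\zeta=a\phi+g$ be the linear solution with the same data as $\psi$. The energy estimate and \eqref{mod} give
\[
\|w-L\zeta\|+\|(\gamma_t-g_t)/\la r\ra\|\les R^3\delta^2\qquad\text{on }J .
\]
By Lemma~\ref{l:kernel}(a), $\int\|(g_t,L\zeta)/\la r\ra\|^2dt\les\delta^2$. Hence $\int_J\cW\,dt\les\delta^2+R^7\delta^4\les\delta^2$.
\end{proof}

\subsection{Global existence}
Suppose that $M\le0$ on $[T,t]$. In $r<\tau/2$ we have $P\les\la r/\mu\ra^{-2}+\delta^2$, while in $r<2\mu$ we have $P\ges1$. In $\tau/2<r<\tau$ we write $p^2-w^2=(p+w)(p-w)$ and use Lemma~\ref{l:coer}. Together with \eqref{mod} this gives
\[
-\int_0^\tau P(p^2-w^2)\,rdr\le-c\,\mu'^2+C\cW+C\theta^{5/2}.
\]
By the Hardy and Cauchy--Schwarz inequalities,
\[
\int_T^t\theta^2dt+\sup_{[T,t]}\frac{\mu^2}\tau\les\frac1T+\int_T^t\mu'^2dt .
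\]
Since $\theta$ is small, Lemma~\ref{l:led} shows that the integral of $\cW+\theta^{5/2}$ is a small multiple of the right side. Now \eqref{M'}, \eqref{MT} and \eqref{cone} yield
\[
M(t)\le-\frac{\eta\ell}{3T}+C\frac{\eta^2\ell}T\le-\frac{\eta\ell}{4T}.
\]
By continuity this holds on all of $[T,T_+)$. From \eqref{co1} we deduce
\begin{equation}\label{lower}
\mu^2\log\frac\tau\mu\ges\frac{\eta\ell}T\,\tau,\qquad\text{and hence}\qquad\frac\sigma{\sqrt{T\tau}}\les\delta .
\end{equation}
Thus $\mu$ is bounded from below, $T_+=\infty$, and $\mu\to\infty$.

\subsection{The rate}
By \eqref{noss}, $\Lambda\to\infty$. We use the time $s=\log\tau$ and the quantities
\[
U=\frac1\tau\int_0^\tau(v+\sin v)\,dr,\qquad\Pi=-\int_0^\tau(1-\cos Q^\mu)\,p\,dr=-\frac1\mu\int_0^\tau p\,\phi^\mu\,rdr .
\]
Lemma~\ref{l:coer} gives $\int_0^\tau|\gamma|\,dr\les\tau\delta$. Also $\partial_t(v+\sin v)=-(1-\cos u)p$. Using Lemma~\ref{l:coer}, \eqref{cone} and \eqref{lower} we obtain
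\begin{equation}\label{U}
U=4\theta\Lambda+O(\delta),\qquad U_s=\Pi-U+O(\delta).
\end{equation}
Writing $p=(p+w)+v_r+\sin v/r$, we also find
\begin{equation}\label{pcone}
\Big|\int_{\tau/2}^\tau p\,dr\Big|\les\delta .
\end{equation}
Hence $|\Pi|\les\theta\Lambda$. So $U$, and therefore $\theta$, change by bounded factors on intervals of unit length in $s$.

Next, by \eqref{dirac} and an integration by parts,
\[
\Pi'=\frac{\mu'}\mu\int_0^\tau(\phi^\mu)^2p\,dr-\frac1\mu\int_0^\tau\phi^\mu(\cos u-\cos Q^\mu)\,w\,dr+O(|p+w|)\big|_{r=\tau}.
\]
In $r<\tau/2$ we substitute $p=\gamma_t-\mu'\phi^\mu/\mu$ and use $|\cos u-\cos Q^\mu|\le|\gamma|$. In $r>\tau/2$ we use $|\cos u-\cos Q^\mu|\les\theta^2\Lambda^2$. This gives
\[
\Pi'=-\frac{2\mu'^2}\mu+\frac1\mu\,O\big(\delta\,\cW^{1/2}+\theta^{5/2}\big)+O(|p+w|)\big|_{r=\tau}.
\]
By Lemma~\ref{l:led}, the average of $\cW$ over a unit interval in $s$ is $O(\theta^{9/4}\Lambda)$. So, by \eqref{cone}, the increment of $\Pi$ over an interval of length at most one in $s$ is
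\begin{equation}\label{dPi}
\Delta\Pi=-2\int\frac{\mu'^2}\theta\,ds+O\Big(\theta^{9/8}\Lambda+\frac\sigma{\sqrt{T\tau}}\Big).
\end{equation}
To control $\mu'$, we take the norm of $\tau p+c\phi^\mu=\tau\gamma_t+(c-\mu'/\theta)\phi^\mu$ over $r<\mu\theta^{-1/16}$. For any constant $c$ this yields
\begin{equation}\label{mu'}
(\mu'-c\theta)^2\Lambda\les\tau^{-2}\|\tau p+c\phi^\mu\|^2_{r<\tau/\Lambda}+\theta^{-1/8}\cW .
\end{equation}

Taking $c=0$, we see that the average of $\mu'^2$ is $O(\theta^2)$. So $\Delta\Pi=O(\delta)=O(U\Lambda^{-1/2})$. Combined with \eqref{U}, this shows that the ratio $\nu=\Pi/U$ satisfies
\[
\nu(s+h)=\frac{\nu(s)}{\nu(s)+(1-\nu(s))e^{-h}}+O(\Lambda^{-1/2}),\qquad0\le h\le1,
\]
provided that $\nu(s)\ge0$. At time $T$ we have $\nu\ges\eta$ by \eqref{ex3}, while $\Lambda^{-1/2}\ll\eta$ at all times. Hence $\nu$ stays bounded away from zero, and $\nu\to1$. We conclude that
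\[
\Pi=(4+o(1))\theta\Lambda,\qquad U_s=o(U),\qquad\theta=\tau^{-o(1)} .
\]
In particular the error in \eqref{dPi} is $o(\theta)$, and $\theta$ changes by a factor $1+o(1)$ on unit intervals in $s$.

It remains to show that $\mu'$ is close to $\theta$ on average. In the next three displays the norms and the inner product are taken over $r<\tau/\Lambda$. In this region
\[
\|\phi^\mu\|^2=(4+o(1))\mu^2\Lambda,\qquad\|rw\|+\|\gamma\|+\|P\|\les\mu .
\]
We use $M\le0$ in \eqref{square}, and apply \eqref{hardy2} with $R=\tau/\Lambda$. This gives
\[
\|\tau p+\tfrac12\phi^\mu\|^2\le(\tfrac14+o(1))\|\phi^\mu\|^2 .
\]
On the other hand, by \eqref{co2} and \eqref{pcone},
\[
\la\tau p,\phi^\mu\ra=-\tau\mu\,\Pi+O\big(\tau\mu\,\delta\sqrt{\log\Lambda}\big)=-(1+o(1))\|\phi^\mu\|^2 .
\]
Adding these two relations and $\frac34\|\phi^\mu\|^2$, we obtain $\|\tau p+\phi^\mu\|^2_{r<\tau/\Lambda}=o(\mu^2\Lambda)$. By \eqref{mu'} with $c=1$, the average of $(\mu'-\theta)^2$ is $o(\theta^2)$. So over a unit interval in $s$, \eqref{dPi} becomes
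\[
\Delta\Pi=-(2+o(1))\theta=-\frac{1+o(1)}{2\Lambda}\,\Pi .
\]
Since $\log(1/\Pi)=(1+o(1))\Lambda$, it follows that $\Lambda^2=(1+o(1))\log t$. As $\lambda=e^\Lambda/\tau$, this is \eqref{rate3}. \qed

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Proposition~\ref{p:trap} provides $\Phi$ and proves (a). It also shows that every solution off the graph of $\Phi$ exits, with $\beta(T)$ of the same sign as $s-\Phi(\psi^\perp)$. Parts (b) and (c) are then Propositions~\ref{p:blow} and \ref{p:exp}.
\end{proof}

\end{document}
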